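\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\by}{\bar y}
\newcommand{\bp}{\bar p}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Vlasov-Poisson with a point charge: large data]{Scattering and rings for the Vlasov-Poisson system with a point charge: large data of either sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vlasov-Poisson system with a point charge, for axisymmetric data of any size. Each interaction may be attractive or repulsive. We show that every solution splits into a core concentrated near the axis, at most countably many expanding rings, and a remainder which undergoes modified scattering in $L^1$. Rings do occur when the gas is attractive. In the radial case there are none, and we find the optimal mass below which the whole gas scatters.
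\end{abstract}

\maketitle

\section{Vlasov-Poisson with a point charge}

We study the long time behavior of a collisionless gas $f(t,x,v)\ge0$ in $\R^3$ coupled to a point charge at $\xi(t)$:
\begin{equation}\label{VP}
\begin{gathered}
(\partial_t+v\cdot\nabla_x+F\cdot\nabla_v)f=0,\qquad F=K*(Q\delta_{\xi(t)}+\lambda\rho),\qquad K(x)=\frac{x}{|x|^3},\\
\rho=\int f\,dv,\qquad \frac{d}{dt}\Big(\dot\xi+\beta\iint vf\,dxdv\Big)=0 .
\end{gathered}
\end{equation}
Here $Q\in\R$, $\beta>0$, and the gas is repulsive ($\lambda=1$) or attractive ($\lambda=-1$). The last equation is Newton's law $\ddot\xi=\beta Q(K*\rho)(\xi)$, written as conservation of momentum. The gravitational Vlasov-Poisson system is the case $\lambda=-1$, $Q=0$.

Pausader and Widmayer \cite{PW} proved modified scattering for small, regular, radial data when $Q>0$. Our aim is to remove the conditions on size and sign, and to weaken the symmetry. We assume that
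\begin{equation}\label{data}
0\le f_0\in L^\infty,\qquad (1+|x|+|v|^2)f_0\in L^1,
\end{equation}
and that the data are \emph{axisymmetric}: $f_0$ is invariant under simultaneous rotations of $x$ and $v$ about the third axis, and $\xi(0)$, $\dot\xi(0)$ lie on that axis. We write $M=\|f_0\|_{L^1}$ and $x_\perp=(x_1,x_2)$.

A \emph{flow} is a measurable family $Z_t$ of volume preserving bijections of $\R^6$ (modulo null sets), with $Z_0=\mathrm{id}$, such that $t\mapsto Z_t(z)$ solves $\dot x=v$, $\dot v=F(t,x)$ for a.e.\ $z$. A \emph{solution} is a global axisymmetric pair $(f,\xi)$ as in \eqref{VP} such that $f(t)\circ Z_t=f_0$ for some flow, the kinetic energy is finite, and $H(t)\le H(0)$, where
\[
H=\iint\frac{|v|^2}{2}f+\frac{|\dot\xi|^2}{2\beta}+Q\int\frac{\rho}{|x-\xi|}+\frac\lambda2\iint\frac{\rho(x)\rho(x')}{|x-x'|}.
\]
Since $\|\rho\|_{5/3}\lesssim(\iint|v|^2f)^{3/5}$ and $\||x|^{-1}*\rho\|_\infty\lesssim M+\|\rho\|_{5/3}$, every solution satisfies
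\begin{equation}\label{apriori}
\iint|v|^2f(t)+\|\rho(t)\|_{5/3}\lesssim1,\qquad \iint|x|f(t)\lesssim 1+t .
\end{equation}

\subsection{Main results}

\begin{theorem}\label{main}
Let $\lambda=\pm1$ and $Q\in\R$. All axisymmetric data satisfying \eqref{data} lead to a solution. Every solution can be written as
\[
f=f^{\rm core}+\sum_jf^j+f^{\rm sc},
\]
where the terms are the restrictions of $f$ to at most countably many disjoint sets of trajectories, and the following holds.
\begin{enumerate}
\item (Core) For every $\delta>0$, the mass of $f^{\rm core}(t)$ in $\{|x_\perp|\ge\delta t\}$ tends to $0$.
\item (Rings) For each $j$ there is a circle $\Gamma_j$ around the axis, of radius $r_j>0$, such that along a.e.\ trajectory of $f^j$, both $x/t$ and $v$ converge to the same point of $\Gamma_j$.
\item (Modified scattering) There is $f_\infty$ such that, in $L^p(\R^6)$ for all $1\le p<\infty$,
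\begin{equation}\label{scat}
f^{\rm sc}\big(t,x+tv-D(t,v),v\big)\to f_\infty(x,v),\qquad D(t,v):=\int_1^t\tau F(\tau,\tau v)\,d\tau .
\end{equation}
\end{enumerate}
\end{theorem}

One might expect that all the mass which leaves the axis scatters. This is false for an attractive gas.

\begin{theorem}\label{rings}
In (1) and (2), assume that $|x_1v_2-x_2v_1|\le L$ on the support of $f_0$.
\begin{enumerate}
\item The ring $f^j$ has mass at least $c\,r_j^2/(L\|f_0\|_\infty)$, where $c>0$ is universal.
\item If $\lambda=1$, there are no rings.
\item If $\lambda=-1$, then for all $Q\in\R$ and $M>0$ there is a solution of mass $M$ which consists of a single ring. It has $\xi\equiv0$ and data compactly supported in $\{x\ne0\}$. For some $r_1>0$, its spatial support stays within distance $O(\sqrt t)$ of the circle $\{|x_\perp|=r_1t,\ x_3=0\}$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

We call a solution \emph{radial} if $\xi\equiv0$ and $f(t)$ is invariant under all simultaneous rotations. Radial data lead to such solutions.

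\begin{theorem}\label{radial}
A radial solution has no rings, and the particles of its core satisfy $|x(t)|\le|x(0)|+Ct^{2/3}$. Let $M_c$ be the mass of the core.
\begin{enumerate}
\item If $\lambda=-1$, then $M_c=0$ or $M_c\ge2Q$. If moreover $M\le2Q$, then $f=f^{\rm sc}$. For every $M>\max\{2Q,0\}$ there is a radial solution of mass $M$ with $M_c>0$.
\item If $\lambda=1$, then $M_c\le\max\{-Q,0\}$, and this bound is attained.
\item If $Q>0$, $M_c=0$ and $f_0$ is compactly supported in $\{x\neq0\}$, then $\|K*\rho(t)\|_\infty\lesssim t^{-2}$, and there is $\tilde f_\infty$ such that, in $L^p$ for all $1\le p<\infty$,
\[
f\big(t,x+tv-\ln t\cdot F_\infty(v),v\big)\to\tilde f_\infty,\qquad F_\infty=K*\Big(Q\delta_0+\lambda\int\tilde f_\infty\,dx\Big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item In the notation of \cite{PW}, $Q=q/2$. For an attractive gas, Theorem \ref{radial} thus replaces smallness in a weighted $H^1$ norm by the optimal condition $M\le q$. The reduced equation of \cite{PW} has no centrifugal term, so it is a singular limit of our radial setting. That work also gives uniqueness and a rate of convergence, which we do not claim for data as rough as \eqref{data}.
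\item The correction $D$ is that of Dollard \cite{Dol}. It can be replaced by $\ln t\cdot F_\infty$ when $t^2F(t,t\,\cdot)$ converges fast enough. We do not know such a rate in the presence of a core.
\item The statement one would most like to have is a description of all solutions with no symmetry. We do not prove this. Proposition \ref{wave} below needs no symmetry, but without axisymmetry we cannot tell which trajectories scatter. Nor do we describe the internal dynamics of the core.
\end{enumerate}
\end{remark}

\subsubsection{Prior work}
Global solutions with a repulsive point charge are constructed in \cite{CLS,DMS,MMP,Wang}. The small data theorem of \cite{PW} was extended to nonradial perturbations by Pausader, Widmayer and Yang \cite{PWY}. Kepka and Widmayer \cite{KW} treated small radial data on hyperbolic orbits around an attractive point mass, and Breton \cite{Bre} studied the radial Vlasov-Maxwell analogue. For small data without a charge, see \cite{FOPW,IPWW}.

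The descriptions of large solutions in \cite{Hor,Pan} concern a repulsive radial gas without a charge, and Bigorgne \cite{Big} proved that such solutions are asymptotically stable. We know of no earlier scattering theorem for general large axisymmetric solutions with an attractive gas, and of no earlier construction of rings. Theorem \ref{radial}(2) is a sharp classical counterpart of the ionization bounds of Lenzmann and Lewin \cite{LL} for the Hartree equation.

\subsubsection{Our approach}
With attractive forces, the pseudoconformal law is not coercive. We replace it by an estimate that does not see signs. It comes from Serre's compensated integrability \cite{Ser1,Ser2}, applied in the meridian plane to a family of stopped trajectories. Wang \cite{Wang} also uses Serre's method for selected groups of particles, to propagate moments.

The variables \eqref{lens} are those of \cite{FOPW}. Strong convergence relies on the logarithmic functional of Crippa and De Lellis \cite{CDL}, with different weights on position and velocity as in \cite{BBC,CLS}. Rings are constructed backwards in time, in the spirit of \cite{Mer}, using an energy estimate around a steady state of the kind familiar from \cite{GR}.

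\subsection{Overview and ideas of the proof}

\subsubsection{The meridian phase space}
For $t\ge1$, the change of variables
\begin{equation}\label{lens}
s=1/t,\qquad y=x/t,\qquad p=x-tv
\end{equation}
preserves phase space volume. With $'=d/ds$, the characteristics become
\[
y'=p,\qquad p'=s^{-1}F_s(y),\qquad F_s=K*\mu_s,
\]
where $\mu_s$ is the image of $Q\delta_{\xi(t)}+\lambda\rho(t)$ under $x\mapsto x/t$. In cylindrical coordinates $(y_r,\theta,y_3)$, let $\by=(y_r,y_3)$, $\bp=(p_r,p_3)$ and $\ell=y_1p_2-y_2p_1$. Then $\ell$ is conserved, $dydp=d\by\,d\bp\,d\theta\,d\ell$, and
\begin{equation}\label{merid}
\by'=\bp,\qquad \bp'=s^{-1}\bar F_s(\by)+(\ell^2/y_r^3,0),
\end{equation}
where $\bar F_s$ denotes the meridian components of $F_s$.

\subsubsection{The critical scale}
Away from the axis, \eqref{merid} resembles a planar Coulomb system with coupling $1/s$. Its natural scales are $|\by-\by(0)|\sim s^{1/2}$ and $|\bp|\sim s^{-1/2}$, and they preserve volume. We first show that $|\bp|\lesssim s^{-1/2}$ on average, for any source. The constant is small if the limits $\by(0)$ do not concentrate at a point. A second argument then improves the exponent and yields scattering. Rings correspond to the remaining case.

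\subsection{Organization of the paper}
Section \ref{lin} treats transport in a given axisymmetric field. In Section \ref{nonlin} we construct solutions and prove Theorems \ref{main}, \ref{rings} and \ref{radial}, in this order.

\section{Linear equation}\label{lin}

In this section $(\mu_s)_{0<s\le1}$ is any measurable family of axisymmetric signed measures of total variation at most $M_0$, whose field admits a flow. Trajectories are labeled by $z\in\R^6$, and $|G|$ is the Lebesgue measure of a set of labels.

\subsection{The force along trajectories}
Let $\tilde y$ run over the circle with meridian coordinates $a=(a_r,a_3)$, and let $d=|\by-a|$. Then $|y-\tilde y|^2=d^2+2y_ra_r(1-\cos\theta)$. Denoting the average in $\theta$ by $\langle\cdot\rangle$, we have
\[
\langle|y-\tilde y|^{-2}\rangle=d^{-1}(d^2+4y_ra_r)^{-1/2}\le (d\,y_r)^{-1}.
\]
Hence, if $\nu_s$ is the projection of $|\mu_s|$ to the meridian half-plane,
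\begin{equation}\label{force}
|F_s(y)|\le\frac1{y_r}\int\frac{d\nu_s(a)}{|\by-a|}.
\end{equation}
The meridian field of a unit charge spread over the circle is
\begin{equation}\label{kernel}
\kappa\,(\by-a)+(\kappa_1,0),\qquad \kappa=\langle|y-\tilde y|^{-3}\rangle,\quad\kappa_1=a_r\langle(1-\cos\theta)|y-\tilde y|^{-3}\rangle .
\end{equation}
Note that $\kappa$ is symmetric in $(\by,a)$. The substitution $u=2\sin(\theta/2)$ shows that, on compact subsets of the open half-plane,
\begin{equation}\label{kernel2}
\kappa=\frac1{\pi\sqrt{y_ra_r}\,d^2}+O(\ln(2+1/d)),\qquad 0\le\kappa_1\lesssim\ln(2+1/d).
\end{equation}

A \emph{population} is a measure $d\sigma=h(z)dz$ of finite mass $m$, with $h\ge0$ bounded and $|\ell|\le L$ wherever $h\ne0$. At each time, the image of $\sigma$ under $(\by,\bp)$ has density at most
\[
b:=4\pi L\|h\|_\infty .
\]
We use Serre's inequality \cite{Ser1,Ser2}: if $A\in L^1(\R^3)$ is a compactly supported field of symmetric nonnegative $3\times3$ matrices whose row-wise divergence is a finite measure, then
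\begin{equation}\label{serre}
\int(\det A)^{1/2}\le C\|\operatorname{Div}A\|_{\mathcal M}^{3/2}.
\end{equation}

\begin{lemma}\label{CI}
Suppose that each trajectory of a population is followed during a measurably chosen compact interval $J\subset[s/2,s]$, possibly empty, on which it avoids the axis. Let $n_\tau$ be the density of $\by(\tau)$ among the trajectories followed at time $\tau$, and set
\[
N(\tau)=\|n_\tau\|_{L^{5/2}(\R^2)}^{5/6},\qquad V=\int\Big(\sup_J|\bp|+\int_J|\bp'|\,d\tau\Big)d\sigma .
\]
Then, with a universal constant,
\begin{equation}\label{CIest}
\int_{s/2}^sN(\tau)\frac{d\tau}\tau\le C m^{1/6}(bV/s)^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
By monotone convergence we may assume that $\by$ and $\bp$ are uniformly bounded on $J$. Let $g(\tau,\by,\bp)\le b$ be the density of the followed trajectories, and let $A=\int(1,\bp)\otimes(1,\bp)\,g\,d\bp$. For a test function $\phi$,
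\[
\int A\nabla_{\tau,\by}\phi=\int\!\!\int_J(1,\bp)\frac{d}{d\tau}\phi(\tau,\by(\tau))\,d\tau\,d\sigma .
\]
Integrating by parts, the time component of $\operatorname{Div}A$ has mass at most $2m$, and the other two have mass at most $2V$. We apply \eqref{serre} with the time variable $k\tau$ and get $\int(\det A)^{1/2}\lesssim k(m+V/k)^{3/2}$. The choice $k=V/m$ gives the bound $m^{1/2}V$.

We have $\det A=n\det S$, where $S=\int(\bp-\bp_0)\otimes(\bp-\bp_0)g\,d\bp$ and $\bp_0$ is the local mean of $\bp$. An area preserving linear change of $\bp$ makes $S$ a multiple of the identity, and $g\le b$ forces its trace to be at least $n^2/(2\pi b)$. Thus $(\det A)^{1/2}\ge n^{5/2}/(4\pi b)$. Therefore $\int N^3d\tau\lesssim b\,m^{1/2}V$, and H\"older's inequality gives \eqref{CIest}.
\end{proof}

For any $R_0>0$, the integral of $n_\tau/|\by-a|$ over $B(a,R)$ is at most $CR_0^{1/5}\|n_\tau\|_{5/2}+R_0^{-1}n_\tau(B(a,R))$. Optimizing in $R_0$,
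\begin{equation}\label{static}
\int_{B(a,R)}\frac{n_\tau\,d\by}{|\by-a|}\le C\,n_\tau(B(a,R))^{1/6}N(\tau),\qquad 0<R\le\infty .
\end{equation}
If $y_r\ge\delta$ on the followed trajectories, \eqref{force} now gives
\begin{equation}\label{meanforce}
\int_{\rm followed}|F_\tau(y)|\,d\sigma\le\alpha N(\tau)+C_1
\end{equation}
for any $R$ and any constants such that
\begin{equation}\label{alpha}
\alpha\ge\frac C\delta\int n_\tau(B(a,R))^{1/6}d\nu_\tau(a),\qquad C_1\ge\frac{mM_0}{\delta R}.
\end{equation}
In particular $\alpha=CM_0m^{1/6}/\delta$, $C_1=0$ is always admissible.

\begin{lemma}\label{growth}
Let a population satisfy $y_r(s_0)>\delta$ and $V_*=\int|\bp(s_0)|d\sigma<\infty$. Follow each trajectory from $s_0$ downwards, stopping it if $y_r$ reaches $\delta$. Let $V(s)$ be the quantity of Lemma \ref{CI} for $[s/2,s]$. If \eqref{meanforce} holds for $\tau\le s_0$, then for $s\le s_0$, with a universal constant,
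\begin{equation}\label{Vbound}
V(s)\le C(s_0/s)^{1/4}\big(V_*+C_1+mL^2\delta^{-3}\big)+C\alpha^{3/2}m^{1/4}b^{1/2}s^{-1/2}.
\end{equation}
If the trajectories are followed upwards on $[s_0,\Lambda s_0]\subset(0,1]$, the same bound holds there with $C=C(\Lambda)$.
\end{lemma}

\begin{proof}
Let $s_j=2^{-j}s_0$. Write $V(s_j)=S_j+I_j$, where $S_j$ is the integral of $\sup_J|\bp|$, and set $S_{-1}=V_*$. For any finite range of $j$, we may assume these are finite by truncating the population. Put $X_j=\alpha^{3/2}m^{1/4}(b/s_j)^{1/2}$ and $C_2=C_1+mL^2\delta^{-3}$. By \eqref{merid}, \eqref{meanforce} and \eqref{CIest},
\[
S_j\le S_{j-1}+I_j,\qquad I_j\le CX_j^{2/3}(S_{j-1}+2I_j)^{1/3}+C_2 .
\]
Young's inequality gives $I_j\le(2^{1/4}-1)S_{j-1}+C(X_j+C_2)$. Since $X_j=2^{j/2}X_0$, iterating proves \eqref{Vbound}. Upwards, we use the same recursion for finitely many steps.
\end{proof}

\subsection{Escaping trajectories}
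Let $\mathcal E=\{z:\liminf_{s\to0}y_r(s)>0\}$. This is a countable union of sets $G$ of finite measure on which $\ell$ is bounded, $y_r>\delta$ on some interval $(0,s_0]$, and $|\bp(s_0)|$ is integrable. On such a set, \eqref{Vbound} gives $\sum_js_jV(s_j)<\infty$. Moreover the azimuthal component $\ell/y_r$ of $p$ is bounded. Hence for a.e.\ $z\in\mathcal E$, both $y$ and $v=y-sp$ converge to the same limit $u(z)$. We denote its meridian coordinates by $\bar u(z)$.

We call such a set $G$ \emph{tame} if in addition $\by\to\bar u$ uniformly on $G$. Finite unions of tame sets are tame, by \eqref{Vbound}. By Egorov's theorem, tame sets exhaust $\mathcal E$.

At most countably many of the sets $\mathcal R_a=\{z\in\mathcal E:\bar u(z)=a\}$ have positive measure. Let $\mathcal S$ be the complement of their union in $\mathcal E$.

\begin{proposition}\label{slow}
For a.e.\ $z\in\mathcal S$, $|p(s)|=O(s^{-1/40})$ as $s\to0$.
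\end{proposition}

\begin{proof}
Let $G\subset\mathcal S$ be tame and $d\sigma=1_Gdz$. The distribution of $\bar u$ on $G$ has no atoms, so
\[
\omega(R):=\sup_a|\{z\in G:|\bar u-a|\le R\}|\to0\qquad\text{as }R\to0 .
\]
For fixed $R$ and small $\tau$ we have $n_\tau(B(a,R))\le\omega(2R)$, so \eqref{alpha} allows $\alpha\lesssim\omega(2R)^{1/6}$. We apply Lemma \ref{growth} from a small enough time and then let $R\to0$. This gives $V(s)=o(s^{-1/2})$.

Fix $\eps>0$. Below, $o(\cdot)$ refers to $s_0\to0$ with $\eps$ fixed. Let
\[
P_0=\eps s_0^{-1/2},\qquad P(s)=P_0(s_0/s)^{1/40},\qquad R_0=s_0P_0 .
\]
We have $|\bp(s_0)|\le P_0$ outside a subset of $G$ of measure $o(1)$. Follow the remaining trajectories downwards as long as $|\bp|\le2P$, and let $n_s$ now be their density. Then $n_s\lesssim P(s)^2$.

Write a radius $R\le R_0$ as $R=\tau P(\tau)$ with $\tau\le s_0$. If $\tau\ge s$, a trajectory followed at time $s$ has moved by at most $3R$ since time $\tau$, so $n_s(B(a,R))\le n_\tau(B(a,4R))$. If $\tau<s$, then $P(s)\le P(\tau)$. In both cases
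\[
n_s(B(a,R))\lesssim R^2P(\tau)^2\le R^2P_0^2(R_0/R)^{1/2}.
\]
For $R\ge R_0$ we use $n_s(B(a,R))\le\omega(R+o(1))$. Thus, uniformly in $a$ and $s\le s_0$,
\[
\int\frac{n_s\,d\by}{|\by-a|}=\int_0^\infty n_s(B(a,R))\frac{dR}{R^2}\lesssim R_0P_0^2+o(R_0^{-1})=(\eps^2+o(1))P_0 .
\]
A trajectory that gets stopped has $\int|\bp'|P^{-1}ds\ge1$ over its followed part. By \eqref{merid} and \eqref{force}, such trajectories have measure at most
\[
C\int_0^{s_0}\frac{(\eps^2+o(1))P_0+1}{P(s)}\frac{ds}s\lesssim\eps^2+o(1).
\]
So the claim fails on a subset of $G$ of measure $O(\eps^2)$, and $\eps$ is arbitrary.
\end{proof}

\subsection{Strong limit}
In the variable $s$, the correction in \eqref{scat} is $D_s=\int_s^1F_\tau\,d\tau/\tau$. We smooth it. Let $K_\eps(x)=x(|x|^2+\eps^2)^{-3/2}$, $F^\flat_s=K_{s^{1/10}}*\mu_s$ and $D^\flat_s=\int_s^1F_\tau^\flat\,d\tau/\tau$. Then
\begin{equation}\label{flat}
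\|F_s-F_s^\flat\|_{L^1}\lesssim s^{1/10},\qquad |D^\flat_s|\lesssim s^{-1/5},\qquad|\nabla D_s^\flat|\lesssim s^{-3/10}.
\end{equation}
Set $q=p+D_s^\flat(y)$. The map $\Phi_s:z\mapsto(q(s),y(s))$ is a volume preserving bijection, and
\begin{equation}\label{qeq}
q'=s^{-1}(F_s-F_s^\flat)(y)+p\cdot\nabla D_s^\flat(y).
\end{equation}

\begin{proposition}\label{wave}
As $s\to0$, the maps $\Phi_s^{-1}$ converge locally in measure.
\end{proposition}

\begin{proof}
Fix a ball $B\subset\R^6$ of radius $R\ge1$ centered at $0$. Constants may depend on $R$. Let $s_1\le s_0$ with $s_0$ small. Follow the trajectories with $\Phi_{s_1}(z)\in B$ in both directions within $(0,s_0]$, as long as $|q|\le2R$. Their positions $y(s)$ have bounded density, and $|p|\lesssim s^{-1/5}$. By \eqref{flat} and \eqref{qeq}, $\iint|q'|\,dsdz\lesssim s_0^{1/10}$. Hence, outside a set of measure $O(s_0^{1/20})$,
\begin{equation}\label{persist}
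|q(s)-q(s_1)|\le s_0^{1/20},\qquad|y(s)-y(s_1)|\lesssim s_0^{4/5}\qquad\text{for all }0<s\le s_0 .
\end{equation}

Now let $s_2\le s_1\le s_0$, and compare the trajectories $z_i=\Phi_{s_i}^{-1}(w)$, $i=1,2$, for $w\in B$. We write $\Delta$ for their difference. Apply \eqref{persist} to both, and once more to $z_2$ with $s_1$ in place of $s_0$. After discarding a set of $w$ of measure $O(s_0^{1/20})$, both have $|q|\le2R$ on $(0,s_0]$, and by \eqref{flat}
\[
|\Delta y(s_1)|\lesssim s_1^{4/5},\qquad|\Delta p(s_1)|\le Cs_1^{1/20}.
\]
Let $Y(s)=Cs_1^{1/20}+\int_{s_1}^s|\Delta p'|$. On $[s_1,s_0]$ we have $|\Delta p|\le Y$ and $|\Delta y|\lesssim(s+s_1^{1/2})Y$.

With $k(x)=|x|^{-3}1_{|x|\ge s_1}$ and $e(x)=|x|^{-2}1_{|x|<s_1}$, there holds
\[
|K(x)-K(\tilde x)|\lesssim|x-\tilde x|\big(k(x)+k(\tilde x)\big)+e(x)+e(\tilde x).
\]
Therefore
\[
\frac{Y'}Y\lesssim\sum_{i=1,2}\Big[\Big(1+\frac{s_1^{1/2}}s\Big)(k*|\mu_s|)(y_i)+\frac{s_1^{-1/20}}s(e*|\mu_s|)(y_i)\Big].
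\]
The $y_i(s)$ have bounded density and bounded mass. So the two convolutions have integrals in $w$ of size $O(|\ln s_1|)$ and $O(s_1)$ respectively. As $s_1\to0$, we obtain
\[
\int\ln\frac{Y(s_0)}{Y(s_1)}\,dw\lesssim(s_0+o(1))|\ln s_1| .
\]
Thus $Y(s_0)\lesssim s_1^{1/40}$ outside a further set of measure $O(s_0)+o(1)$.

The two states at time $s_0$ are then close, lie in a bounded set, and are each distributed with density at most $1$. Lusin's theorem for the inverse flow at time $s_0$ gives, for every $\eta>0$,
\[
\limsup_{s_2\le s_1\to0}|\{w\in B:|z_1-z_2|>\eta\}|\lesssim s_0^{1/20}.
\]
It remains to let $s_0\to0$.
\end{proof}

\begin{proposition}\label{strong}
If $h\in L^1$ vanishes outside $\mathcal S$, then $(h\circ Z_t^{-1})(x+tv-D(t,v),v)$ converges in $L^1$ as $t\to\infty$.
\end{proposition}

\begin{proof}
On the set where $|p(s)|\le Rs^{-1/40}$ for all $s$, the position $y(s)$ has density $O(R^3s^{-3/40})$. By \eqref{flat}, the right side of \eqref{qeq} is therefore integrable on $(0,1)$ along a.e.\ such trajectory. By Proposition \ref{slow}, $\Phi_s$ converges a.e.\ on $\mathcal S$, so the functions $g_s=h\circ\Phi_s^{-1}$ are tight as $s\to0$. They converge in $L^1_{\rm loc}$, by Proposition \ref{wave} and approximation of $h$ by functions in $C_c$. Hence $g_s\to g_0$ in $L^1$.

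The function in the statement is $g_s\circ T_s$, where $T_s(x,v)=(q,y)$ is the volume preserving map given by
\[
p=x-D_s(v),\qquad y=v+sp,\qquad q=p+D_s^\flat(y).
\]
By \eqref{flat}, $D_s-D_s^\flat$ has a limit $D_*$ in $L^1(\R^3)$. Using \eqref{flat} again, $T_s$ converges locally in measure to the shear $T_0(x,v)=(x-D_*(v),v)$. All these maps preserve volume, so $g_s\circ T_s\to g_0\circ T_0$ in $L^1$.
\end{proof}

\section{Nonlinear analysis}\label{nonlin}

From now on, the \emph{mass} of a set of labels refers to $f_0\,dz$.

\subsection{Global existence}\label{exist}
Replace $K$ by $K_\eps$ in \eqref{VP}. This kernel is bounded and Lipschitz, so there is a unique global solution, with flow $Z^\eps$. It has the symmetries of the data and conserves the corresponding energy. Thus \eqref{apriori} holds uniformly in $\eps$, and $\dot\xi_\eps$ is bounded. Along a subsequence, $\xi_\eps$ converges locally uniformly and $\rho_\eps(t)$ converges weakly for all $t$. The fields $E_\eps=K_\eps*\rho_\eps$ then converge in $L^1_{\rm loc}(dtdx)$. They satisfy $\|E_\eps\|_{15/4}+\|\nabla E_\eps\|_{5/3}\lesssim1$, since $K_\eps$ is the convolution of $K$ with a probability density.

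Fix $T$ and a bounded set of labels with $|\ell|\ge\ell_0>0$. Let $r=|x_\perp|$ and $I=\int_0^t|F_\eps|$ along a trajectory, with $t\le T$. Since $\ddot r\ge\ell_0^2r^{-3}-|F_\eps|$, we have $\int_0^tr^{-3}\lesssim1+I$. As $|F_\eps|\le|E_\eps|+|Q|r^{-2}$, H\"older's inequality gives
\[
I\le\int_0^t|E_\eps|+C(1+I)^{2/3},\qquad\text{hence}\qquad I\lesssim1+\int_0^t|E_\eps| .
\]
Stop the trajectories when their speed reaches a large value $P$. Their spatial density is $O(P^3)$, so its $L^{15/11}$ norm is $O(P^{4/5})$. Hence only a set of measure $O(P^{-1/5})$ is stopped before time $T$.

The other trajectories stay in a compact set $\mathcal K\subset\{r\ge\ell_0/P\}$, where the field of the charge is uniformly Lipschitz. As in \cite{CDL}, we bound the difference quotients of $E_\eps$ by the maximal function of $\nabla E_\eps$. Integrating over the labels which stay in $\mathcal K$ for both $\eps$ and $\eps'$, we get
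\[
\int\sup_{t\le T}\ln\Big(1+\frac{|Z_t^\eps-Z_t^{\eps'}|}{\eta}\Big)dz\le C(P,T)\qquad\text{whenever }\eta\ge\|F_\eps-F_{\eps'}\|_{L^1([0,T]\times\mathcal K)} .
\]
So $Z^\eps$ converges locally in measure, uniformly on $[0,T]$. The same argument, run backwards, applies to the inverses. The limit is a flow for the limiting field, and $f_\eps(t)\to f_0\circ Z_t^{-1}$ in $L^1$. By \eqref{apriori}, the momentum and the potential energy pass to the limit, and the kinetic energy is lower semicontinuous. We obtain a solution, which is radial if the data are.

\subsection{Asymptotic behavior}

\begin{proof}[Proof of Theorem \ref{main}]
Section \ref{lin} applies with $M_0=|Q|+M$. Let $f^{\rm sc}$, $f^j$ and $f^{\rm core}$ be the restrictions of $f$ to $\mathcal S$, to the sets $\mathcal R_a$ of positive mass, and to the complement of $\mathcal E$. Statement (2) holds by construction. Statement (3) follows from Proposition \ref{strong} and the $L^\infty$ bound. It remains to show that the mass of $\{y_r(s_0)\ge4\delta\}\setminus\mathcal E$ tends to $0$ with $s_0$.

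By \eqref{apriori}, the integrals of $|y(s)|$ and $s|p(s)|$ against $f_0dz$ are bounded. Up to a mass which is small uniformly in $s_0$, we may thus restrict to $|\ell|\le L$ and $|p(s_0)|\le L/s_0$, with $L$ large. Let $\sigma$ be $f_0dz$ restricted to these labels and to $\{y_r(s_0)\ge4\delta\}$.

Fix $\Lambda\ge2$. Follow the trajectories in both directions within $(0,\Lambda s_0]$ until $y_r=\delta$. Lemma \ref{growth} gives $V(s)\lesssim_\Lambda1/s$. Summing \eqref{CIest} and \eqref{meanforce} over dyadic intervals,
\[
\int\!\!\int_{\rm followed}|F_\tau(y)|\,d\tau\,d\sigma\lesssim_\Lambda s_0^{1/3}.
\]
So outside a mass $o(1)$ we have $\int|F_\tau|d\tau\le\delta/(2\Lambda)$. Since $y_r''\ge-|F_\tau|/\tau$, these trajectories satisfy, while they are followed,
\[
y_r(s)\ge4\delta+(s-s_0)y_r'(s_0)-\delta/2 .
\]
If $s_0y_r'(s_0)\le2\delta$, the trajectory is never stopped on $(0,s_0]$, so it belongs to $\mathcal E$. Otherwise it is not stopped on $[s_0,\Lambda s_0]$, and $y_r(\Lambda s_0)\ge2\delta\Lambda$. The second case has mass $O(1/(\delta\Lambda))$, and $\Lambda$ is arbitrary.
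\end{proof}

\subsection{Rings}

\subsubsection{Constraints}

\begin{proof}[Proof of Theorem \ref{rings}(1)]
Let $\mathcal R_a$ have mass $M_a>0$, and let $0<\eps<M_a/2$. Choose a tame set $G\subset\mathcal R_a$ of mass at least $M_a-\eps$. Let $d\sigma=1_Gf_0dz$ and $b=4\pi L\|f_0\|_\infty$.

By Theorem \ref{main}(1) and the convergence of $\by$ on $\mathcal E$, there is $R>0$ such that, for small $s$,
\begin{equation}\label{nearby}
\nu_s(B(a,2R))\le M_a+\eps,\qquad \by(s)\in B(a,R)\ \text{ on }G .
\end{equation}
With $\delta=a_r/2$, \eqref{alpha} allows $\alpha=CM_a^{7/6}/a_r$. Lemma \ref{growth} then gives, for small $s$ and with universal constants,
\begin{equation}\label{ringbd}
V(s)\le CM_aWs^{-1/2},\qquad\int|\by(s)-a|\,d\sigma\le CM_aWs^{1/2},\qquad W:=M_ab^{1/2}a_r^{-3/2}.
\end{equation}
At least half of $\sigma$ therefore lies in $\{|\bp|\le C'Ws^{-1/2},\ |\by-a|\le C'Ws^{1/2}\}$. This set has volume $O(W^4)$, so $M_a\lesssim bW^4$. Equivalently, $M_a\gtrsim a_r^2/b$.
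\end{proof}

\begin{proof}[Proof of Theorem \ref{rings}(2)]
We keep the same notation, with $\lambda=1$. The constants $c,C$ are independent of $\eps$ and $G$, and $s_1$ is small depending on both. By \eqref{ringbd}, we can take $h=C\sqrt{s_1}$ such that half of $\sigma$ has $\by(s)\in B(a,h)$ at each time $s\le s_1$. Let
\[
\phi(\by)=\sqrt{h^2+|\by-a|^2}-h,\qquad I(s)=\int\phi(\by(s))\,d\sigma .
\]
Then $I\ge0$, $I(0+)=0$ and $|I'(s)|\le Cs^{-1/2}$. Since $\phi$ is convex, $I''\ge\int\nabla\phi\cdot\bp'\,d\sigma$.

After symmetrization, the term $\kappa$ of \eqref{kernel} in the field generated by $\sigma$ contributes
\[
\frac1{2s}\iint\kappa\,(\by_1-\by_2)\cdot(\nabla\phi(\by_1)-\nabla\phi(\by_2))\,d\sigma d\sigma\ge\frac c{hs}.
\]
Here we used \eqref{kernel2}, the sign of the integrand, and $\nabla^2\phi\ge c/h$ on $B(a,h)$.

For the other terms we use $|\nabla\phi|\le1$. We have $\kappa_1\le\eps/d+C_\eps$. By \eqref{nearby}, the remaining sources in $B(a,2R)$ have mass at most $2\eps$, and those outside produce a bounded force. The centrifugal term is bounded. By \eqref{force} and \eqref{static},
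\[
I''\ge s^{-1}\big(c/h-C\eps N(s)-C_\eps\big).
\]
For small $s_1$, the first term absorbs $C_\eps$. Using \eqref{CIest} and \eqref{ringbd}, for $s\le s_1$,
\[
I'(s)\le Cs_1^{-1/2}-cs_1^{-1/2}\ln(s_1/s)+C\eps s^{-1/2}.
\]
Integrating over $(0,s_1/\Lambda)$ gives $0\le C-c\ln\Lambda+C\eps\sqrt\Lambda$. This is false if we choose $\Lambda$ large and then $\eps$ small.
\end{proof}

\subsubsection{A planar steady state}
Let $J_l$ denote the Bessel functions, and let $j_*=3.83\ldots$ be the first positive zero of $J_1$. The function $J_0$ decreases on $[0,3]$, and $J_0(3)<0$. For $\zeta,w\in\R^2$ define
\[
n_*(\zeta)=\frac14\Big(1-\frac{J_0(|\zeta|)}{J_0(3)}\Big)1_{|\zeta|<3},\qquad U=\frac1\pi\ln|\cdot|*n_*-\frac{|\zeta|^2}8+U_0,\qquad m_*=\int n_* .
\]
On $\{|\zeta|<3\}$ we have $\Delta n_*=\frac14-n_*$, so the radial function $U+2n_*$ is harmonic there. We choose the constant $U_0$ so that it vanishes. Then $\partial_{|\zeta|}U>0$ at $|\zeta|=3$, and we fix $R_*\in(3,j_*)$ such that $U>0$ for $3<|\zeta|\le R_*$. Set
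\[
e=\frac{|w|^2}2+U(\zeta),\qquad g_*=\frac1{4\pi}1_{\{e<0,\ |\zeta|<3\}},
\]
so that $\int g_*dw=n_*$. For $g(\zeta,w)$ with $n=\int g\,dw$, let
\[
\mathcal H(g)=\iint\Big(\frac{|w|^2}2-\frac{|\zeta|^2}8\Big)g+\frac1{2\pi}\iint\ln|\zeta-\tilde\zeta|\,n(\zeta)n(\tilde\zeta).
\]

\begin{lemma}\label{coercive}
Assume that $0\le g\le\frac1{4\pi}$, that $n$ is supported in $\{|\zeta|\le R_*\}$, and that $\int n=m_*$ and $\int\zeta n=0$. Then
\[
\mathcal H(g)-\mathcal H(g_*)\ge(1-R_*^2/j_*^2)\|n-n_*\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\eta=n-n_*$ and $\psi=\frac1{2\pi}\ln|\cdot|*\eta$. The bound on $g$ gives $\int\frac{|w|^2}2g\,dw\ge n^2$, with equality for $g_*$. The function $U+2n_*$ is nonnegative on the disc $\{|\zeta|\le R_*\}$ and vanishes on the support of $n_*$. Hence
\[
\mathcal H(g)-\mathcal H(g_*)\ge\int\big(\eta^2+(U+2n_*)\eta+\psi\eta\big)\ge\int\eta^2+\int\psi\eta .
\]
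The form $-\int\psi\eta$ is compact and rotation invariant on the $L^2$ functions on the disc which are orthogonal to affine functions. An eigenfunction with eigenvalue $k^{-2}>0$ satisfies $-\psi=k^{-2}\eta+\text{affine}$. Thus $\Delta\eta+k^2\eta=0$, and we may take $\eta=J_l(k|\zeta|)\cos(l\vartheta)$ in polar coordinates.

For $l=0$ and $l=1$, orthogonality gives $J_1(kR_*)=0$ and $J_2(kR_*)=0$ respectively. For $l\ge2$, the $C^1$ matching of $\psi$ with a multiple of $|\zeta|^{-l}\cos(l\vartheta)$ gives $J_{l-1}(kR_*)=0$. In every case $kR_*\ge j_*$.
\end{proof}

\subsubsection{Construction}

\begin{proof}[Proof of Theorem \ref{rings}(3)]
Let $\lambda=-1$, $r_1=M/m_*$ and $a=(r_1,0)$. Consider the gas whose meridian distribution is the image of $r_1n_*$ under $\zeta\mapsto a+\sqrt s\zeta$. Let $\gamma(s)$ be the mean, over this gas, of the meridian force created by itself and by the charge $Q$ at the origin. The term $\kappa$ in \eqref{kernel} cancels in the mean, so $|\gamma(s)|\lesssim|\ln s|$.

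Let $s_0$ be small and $0<s_1<s_0$. Constants below do not depend on $s_0,s_1$. Let $c(s)$ be the mean of $\by(s)$ over the solution to be constructed, and introduce
\[
\tau=\ln s,\qquad\by=c+\sqrt s\,\zeta,\qquad\bp=c'+\frac{w+\zeta/2}{\sqrt s},
\]
so that $w=d\zeta/d\tau$ and $d\by\,d\bp=d\zeta\,dw$. At time $s_1$ we prescribe
\[
c=a,\qquad c'=-\int_{s_1}^{s_0}\gamma(s)\frac{ds}s,\qquad f=\frac{r_1}{2\pi}\,g_*(\zeta,w)\,1_{|\ell|\le1/2}.
\]
These data have mass $M$ and are symmetric across the plane $y_3=0$, so the charge stays at the origin. Bounded densities have log-Lipschitz fields. By the usual local theory, the solution exists for $s\ge s_1$ as long as its support stays in a compact subset of $\{y\ne0\}$.

Let $r_1g$ be the density of $(\zeta,w)$, and $n=\int g\,dw$. Then $0\le g\le\frac1{4\pi}$, $\int n=m_*$ and $\int\zeta n=0$. We make the bootstrap assumptions
\begin{equation}\label{boot}
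|\zeta|\le R_*\ \text{ and }\ |w|^2\le4+2|U(0)|\ \text{ on the support},\qquad|c-a|\le\sqrt s .
\end{equation}
In particular $n$ is bounded. As for $\gamma$, we get $|c''|\lesssim|\ln s|/s$. We have $dw/d\tau=\zeta/4+s^{3/2}(\by-c)''$, so \eqref{merid}, \eqref{kernel} and \eqref{kernel2} give
\begin{equation}\label{planar}
\frac{dw}{d\tau}=\frac\zeta4-\frac1\pi\int\frac{\zeta-\tilde\zeta}{|\zeta-\tilde\zeta|^2}\,n(\tilde\zeta)\,d\tilde\zeta+O(s^{1/4}).
\end{equation}
Hence $d\mathcal H(g)/d\tau=O(s^{1/4})$. By Lemma \ref{coercive} and interpolation,
\[
\|n-n_*\|_2\lesssim s^{1/8},\qquad\|n-n_*\|_4\lesssim s^{1/16}.
\]
The right side of \eqref{planar} is therefore $-\nabla U+O(s^{1/16})$. Along the trajectories of the support, $de/d\tau=O(s^{1/16})$, and so $e\le Cs^{1/16}$. For small $s_0$ this is less than $1$ and less than the value of $U$ at $|\zeta|=R_*$. This improves the first two assumptions.

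By \eqref{kernel}, translating both arguments of $\kappa_1$ by $c-a$ multiplies it by $1+O(|c-a|)$. Consequently
\[
|sc''-\gamma(s)|\lesssim|\ln s|\big(|c-a|+\|n-n_*\|_2\big)+s\lesssim s^{1/10}.
\]
By the choice of $c'(s_1)$, it follows that $|c'|\lesssim\ln^2s$ and $|c-a|\lesssim s\ln^2s$. This improves the last assumption. Thus \eqref{boot} holds on $[s_1,s_0]$, for a fixed small $s_0$.

Now let $s_1\to0$. On compact subintervals of $(0,s_0]$, the supports stay in a fixed compact set away from the axis. There the fields of the gas are uniformly log-Lipschitz and equicontinuous in time. Along a subsequence, the fields and the characteristics converge uniformly, and the distributions at time $s_0$ converge weakly-$*$.

The limit solves \eqref{VP} for $t\ge1/s_0$, has mass $M$, and satisfies $|\by-a|\lesssim\sqrt s$ on its support. It is bounded and compactly supported away from the charge, so it conserves energy. Its characteristics with $\ell\ne0$ are global, by the bound on $I$ in Section \ref{exist}. A translation in time finishes the proof.
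\end{proof}

\subsection{The radial case}
We now prove Theorem \ref{radial}. Let $r=|x|$, and let $m(t,r)$ be the mass in the ball of radius $r$. It is continuous, and $m\lesssim r^{6/5}$ by \eqref{apriori}. The quantity $\Omega=|x\times v|$ is conserved and a.e.\ positive, and
\begin{equation}\label{req}
\ddot r=\frac{\Omega^2}{r^3}+\frac{Q+\lambda m(t,r)}{r^2}\ge-\frac{M_0}{r^2}.
\end{equation}
So $\dot r^2-2M_0/r$ is nondecreasing while $\dot r>0$. If $\dot r>(2M_0/r)^{1/2}$ at some time, then $\dot r$ stays above a positive constant. The force is then integrable and $x/t\to u\ne0$. Otherwise $r(t)\le r(0)+Ct^{2/3}$ and $x/t\to u=0$.

The distribution of $u$ is rotation invariant. It therefore gives no mass to circles or to the punctured axis. Hence there are no rings, and the core consists of the trajectories of the second kind.

\begin{proof}[Proof of (1)]
Suppose that $0<M_c<2Q$, and fix $\eps>0$ with $M_c+4\eps\le2Q$. Choose a subset $G$ of the core with $r(0)$ bounded and with mass $M_G>\max\{M_c-\eps,0\}$. Let $m_G(t,r)$ be its enclosed mass. The particles of $G$ have $r=O(t^{2/3})$ uniformly, so along them $m\le m_G+2\eps$ for large $t$. By symmetrization,
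\[
\int_G\frac{m_G(t,r)}{r^2}f_0\,dz=\frac12\iint_{G\times G}\frac{f_0f_0}{\max\{r,\tilde r\}^2}\le\frac{M_G}2\int_G\frac{f_0}{r^2}\,dz .
\]
Hence, for large $t$, the function $\Psi(t)=\int_Grf_0\,dz$ satisfies
\begin{equation}\label{virial}
\ddot\Psi\ge\int_G\frac{\Omega^2}{r^3}f_0\,dz\ge\Big(\int_G\Omega^{1/2}f_0\,dz\Big)^4\Psi^{-3}.
\end{equation}
The integrals involved are locally integrable in time, because $\ddot r\ge\Omega^2r^{-3}+\frac Q2r^{-2}-C$ and $\int|\dot r|f_0\,dz$ is bounded. Now $\Psi$ is convex and $O(t^{2/3})$, so it is bounded. Then \eqref{virial} gives $\ddot\Psi\ge c>0$, a contradiction.

If $M\le2Q$, the only case left to exclude is $M_c=M=2Q$. The same argument applies with $G=\R^6$ and $\eps=0$, since $\Psi(0)<\infty$ by \eqref{data}.

Finally, let $M>\max\{2Q,0\}$. Take radial data of mass $M$ supported in $\{1\le|x|\le1+\eta,\ |v|\le\eta\}$. As $\eta\to0$, $H(0)\to QM-M^2/2<0$. If $M_c$ were $0$, then $\int\rho/|x|\to0$ by \eqref{apriori}. The potential energy, which is bounded in absolute value by $M_0\int\rho/|x|$, would tend to $0$. For small $\eta$ this contradicts $H(t)\le H(0)<0$.
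\end{proof}

\begin{proof}[Proof of (2)]
Let $Q_-=\max\{-Q,0\}$ and suppose that $M_c>Q_-$. Choose a subset $G$ of the core of mass $M_G>Q_-$, with $r(0)$ bounded and $\Omega\ge\Omega_0>0$. Let $\Psi(t)$ be the maximum of $\int_Sr(t)f_0\,dz$ over the sets $S\subset G$ of mass $M_G-Q_-$. It is Lipschitz and $O(t^{2/3})$, and it is attained at $S_t=\{m_G(t,r(t))\ge Q_-\}$. On $G$,
\[
\ddot r\ge\frac{\Omega_0^2}{r^3}+\frac{m_G(t,r)-Q_-}{r^2},
\]
and the right side is continuous in $t$ and uniformly bounded below. We use $S_t$ as a competitor at times $t\pm h$. By Fatou's lemma and Jensen's inequality,
\[
\liminf_{h\to0}\frac{\Psi(t+h)+\Psi(t-h)-2\Psi(t)}{h^2}\ge\int_{S_t}\frac{\Omega_0^2}{r^3}f_0\,dz\ge c\Psi(t)^{-3}.
\]
A continuous function with positive lower symmetric second derivative is convex. So $\Psi$ is convex, hence bounded. Then $\Psi-c't^2$ is convex for some $c'>0$, which is impossible.

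For $Q<0$, equality holds for the neutral Thomas-Fermi atom. By \cite{LS}, there is a radial $\varphi>0$ with $\varphi=|Q|/|x|-|x|^{-1}*\rho$, where $\rho=c\varphi^{3/2}$, $\int\rho=|Q|$ and $\varphi=O(|x|^{-4})$ at infinity. A suitable multiple of $1_{\{|v|^2\le2\varphi(x)\}}$ is then a steady solution satisfying \eqref{data}, and it has $M_c=|Q|$.
\end{proof}

\begin{proof}[Proof of (3)]
We first bound $r$ from below on the support. We have $m/r^2\lesssim\min\{r^{-4/5},r^{-2}\}$, which is integrable in $r$. By \eqref{req}, $\dot r^2+2Q/r$ therefore increases by at most a constant on any interval where $\dot r<0$. A maximal such interval starts at $t=0$ or at a point with $\dot r=0\ge\ddot r$. At such a point $m\ge Q$, so $r\gtrsim1$. Thus $r\gtrsim1$ at all times, and the support is bounded at finite times.

Let $R(s)=|y(s)|$. Since $M_c=0$, there are $\delta,s_0>0$ such that $\{R(s)\le\delta\}$ has mass at most $Q/2$ for $s\le s_0$. For these times,
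\[
R''\ge\frac{Q}{2sR^2}\ \text{ where }R\le\delta,\qquad R''\ge-\frac Cs\ \text{ everywhere}.
\]
The second bound gives $R'\le C(1+|\ln s|)$ on the support.

Suppose that $R(s)<\min\{\delta,R(s_0)\}$, and let $s_1$ minimize $R$ on $[s,s_0]$. Then $R'(s_1)\ge0$. By the first bound, $R'\ge0$ and $sR'^2+Q/R$ is nondecreasing from $s_1$ until $R=\delta$ or $s=s_0$. At that moment this quantity is $O(1)$. Hence $R\gtrsim1$, that is, $|x|\gtrsim t$ on the support.

It follows that $|K*\rho|=m/r^2\lesssim t^{-2}$. It also follows that $|p|\lesssim1+|\ln s|$, and so $|y-u|\lesssim s(1+|\ln s|)$, uniformly on the support. On any ball $B$, $\|K(\cdot-y)-K(\cdot-u)\|_{L^1(B)}\lesssim|y-u|^{2/3}$. Therefore $\|F_s-F_\infty\|_{L^1(B)}\lesssim s^{1/2}$, where $F_\infty$ is the field of $Q\delta_0$ plus $\lambda$ times the distribution of $u$.

So $D(t,\cdot)-\ln t\cdot F_\infty$ converges in $L^1_{\rm loc}$. Composing \eqref{scat} with the corresponding shears gives the limit $\tilde f_\infty$. Its marginal in $v$ is the distribution of $u$, which identifies $F_\infty$.
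\end{proof}

\begin{thebibliography}{99}
\bibitem{Big} L. Bigorgne, \emph{Homeomorphic modified wave operators for the Vlasov-Poisson system}, arXiv:2606.06488.
\bibitem{BBC} A. Bohun, F. Bouchut, G. Crippa, \emph{Lagrangian solutions to the Vlasov-Poisson system with $L^1$ density}, J. Differential Equations 260 (2016).
\bibitem{Bre} E. Breton, \emph{The Vlasov-Maxwell point charge system: study of the spherically symmetric case}, arXiv:2609.00973.
\bibitem{CDL} G. Crippa, C. De Lellis, \emph{Estimates and regularity results for the DiPerna-Lions flow}, J. Reine Angew. Math. 616 (2008).
\bibitem{CLS} G. Crippa, S. Ligabue, C. Saffirio, \emph{Lagrangian solutions to the Vlasov-Poisson system with a point charge}, Kinet. Relat. Models 11 (2018).
\bibitem{DMS} L. Desvillettes, E. Miot, C. Saffirio, \emph{Polynomial propagation of moments and global existence for a Vlasov-Poisson system with a point charge}, Ann. Inst. H. Poincar\'e C 32 (2015).
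\bibitem{Dol} J. D. Dollard, \emph{Asymptotic convergence and the Coulomb interaction}, J. Math. Phys. 5 (1964).
\bibitem{FOPW} P. Flynn, Z. Ouyang, B. Pausader, K. Widmayer, \emph{Scattering map for the Vlasov-Poisson system}, arXiv:2101.01390.
\bibitem{GR} Y. Guo, G. Rein, \emph{Stable steady states in stellar dynamics}, Arch. Ration. Mech. Anal. 147 (1999).
\bibitem{Hor} E. Horst, \emph{Symmetric plasmas and their decay}, Comm. Math. Phys. 126 (1990).
\bibitem{IPWW} A. Ionescu, B. Pausader, X. Wang, K. Widmayer, \emph{On the asymptotic behavior of solutions to the Vlasov-Poisson system}, arXiv:2005.03617.
\bibitem{KW} B. Kepka, K. Widmayer, \emph{Modified scattering dynamics in the Vlasov-Poisson equation near an attractive point mass}, arXiv:2511.04363.
\bibitem{LL} E. Lenzmann, M. Lewin, \emph{Dynamical ionization bounds for atoms}, Anal. PDE 6 (2013).
\bibitem{LS} E. H. Lieb, B. Simon, \emph{The Thomas-Fermi theory of atoms, molecules and solids}, Adv. Math. 23 (1977).
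\bibitem{MMP} C. Marchioro, E. Miot, M. Pulvirenti, \emph{The Cauchy problem for the 3-D Vlasov-Poisson system with point charges}, Arch. Ration. Mech. Anal. 201 (2011).
\bibitem{Mer} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).
\bibitem{Pan} S. Pankavich, \emph{Exact large time behavior of spherically-symmetric plasmas}, arXiv:2006.11447.
\bibitem{PW} B. Pausader, K. Widmayer, \emph{Stability of a point charge for the Vlasov-Poisson system: the radial case}, arXiv:2008.08013.
\bibitem{PWY} B. Pausader, K. Widmayer, J. Yang, \emph{Stability of a point charge for the repulsive Vlasov-Poisson system}, arXiv:2207.05644.
\bibitem{Ser1} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{Ser2} D. Serre, \emph{Compensated integrability. Applications to the Vlasov-Poisson equation and other models of mathematical physics}, J. Math. Pures Appl. 127 (2019).
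\bibitem{Wang} Z. Wang, \emph{Propagation of energy moments for the plasma-charge model}, arXiv:2610.06134.
\end{thebibliography}

\end{document}
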